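\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Almost isometric Steiner symmetrization]{Randomized Steiner symmetrization of convex bodies: Almost isometric rounding in $9n$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steiner symmetrization is the classical device for deforming a convex body in $\R^n$ into a ball of the same volume. A linear number of steps is known to produce a ball up to a constant factor. However, the best published bound for a small relative error $\eps$ is $O(n^4\log^2(1/\eps))$. In this paper, we prove that $9n$ Steiner symmetrizations bring every convex body within relative error $Cn^{-1/44}$ of a ball. This is the Steiner counterpart of Klartag's theorem on $5n$ Minkowski symmetrizations. It determines the order of the optimal number of steps for all $\eps\geq Cn^{-1/44}$, and in this range it removes the logarithm from the bound $Cn\log(1/\eps)$ conjectured by Klartag. The proof treats Steiner symmetrization as a reflect-and-average scheme with random hyperplanes. We bound the gauge of the symmetrized body by a martingale average, and we recover the sharp radius by an entropy estimate. We also show that independent directions cannot achieve the result.
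\end{abstract}

\maketitle

\let\thefootnote\relax
\footnotetext{Key words: Steiner symmetrization; Randomization; Reflections; Martingales; Entropy; Convergence rate}
\footnotetext{Mathematics subject classification (2020): 52A23, 52A40, 60D05, 60G42}

\section{Introduction}

\subsection{Problem setup}

Let $K\subset\R^n$ be a convex body and let $u$ be a unit vector. The \emph{Steiner symmetral} $S_uK$ is obtained by sliding each chord of $K$ parallel to $u$ until its midpoint lies in $u^\perp$. This operation preserves volume and convexity, and suitable sequences of symmetrals converge to a ball. Many isoperimetric inequalities are proved in this way.

Let $B$ be the Euclidean unit ball. We denote by $N(n,\eps)$ the least number $N$ such that every convex body with $\vol(K)=\vol(B)$ can be transformed, by at most $N$ Steiner symmetrizations, into a body $K'$ with
\begin{equation}\label{goal}
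(1-\eps)B\subset K'\subset(1+\eps)B.
\end{equation}
Klartag \cite{Kla04} proved that $N(n,\eps)\leq Cn^4\log^2(1/\eps)$ for $\eps<1/2$, and conjectured the bound $Cn\log(1/\eps)$. For the Minkowski symmetrization, which is a linear operation, much more is known in high dimension: $5n$ steps give an error that tends to zero as $n\to\infty$ \cite{Kla02}. For the Steiner symmetrization, a linear number of steps is only known to give a ball up to a constant factor \cite{KM03}. We study the problem left between these two theorems:
\begin{quote}
\emph{Is there an absolute constant $C$ such that $Cn$ Steiner symmetrizations achieve \eqref{goal} with $\eps=o(1)$ as $n\to\infty$?}
\end{quote}
A positive answer would not follow from Klartag's conjecture, since the conjectured bound is superlinear whenever $\eps\to0$.

\subsection{Reflecting and averaging}

Let $R_u=I-2uu^\top$ be the reflection through $u^\perp$. Each chord of $S_uK$ is the Minkowski average of a chord of $K$ and its image under $R_u$. In particular,
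\begin{equation}\label{mink}
S_uK\subset\tfrac12(K+R_uK).
\end{equation}
Steiner symmetrization is thus a nonlinear relative of the Douglas-Rachford iteration for linear systems, which averages a point with its image under a product of reflections. Both schemes may fail to converge along badly chosen hyperplanes; for the Steiner symmetrization, see \cite{BKLYZ}.

Han, Su, and Xie \cite{HSX} repaired the many-set Douglas-Rachford iteration by drawing its hyperplanes at random. Their analysis rests on two facts. Reflections are isometries, so that an average of their products has an explicit second moment. Moreover, taking expectations replaces each reflection by one known matrix. We likewise reflect and average with random hyperplanes, although we use no theorem from \cite{HSX}. A sweep through $n$ orthogonal hyperplanes will be controlled by an average over products of reflections, with adaptively biased weights, whose second moment is still known. The identity $\E[R_u]=(1-2/n)I$ for a uniform direction then replaces the curvature along $u$ by a Laplacian.

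\subsection{Our contribution}

We answer the above question affirmatively. The main results are the following.

\begin{itemize}
\item[1.] We prove that $9n$ Steiner symmetrizations achieve \eqref{goal} with $\eps=Cn^{-1/44}$ (Theorem \ref{thm-main}). Hence $n-1\leq N(n,\eps)\leq 9n$ whenever $Cn^{-1/44}\leq\eps<1$.
\item[2.] The inclusion \eqref{mink} controls $S_uK$ only from outside. We establish a comparison that controls it from inside (Theorem \ref{thm-comp}). As a result, for a body at bounded distance from $B$, $2n$ symmetrizations bring the maximum of the gauge down to its initial spherical mean, up to a small error (Theorem \ref{thm-sweep}).
\item[3.] We show that, for such a body, $2n$ symmetrizations bring the mean of the gauge down to the value dictated by the volume (Theorem \ref{thm-ent}).
\end{itemize}
We make no claim about accuracies $\eps<Cn^{-1/44}$, and we have not optimized the numbers $9$ and $1/44$.

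\subsection{Notations}

We write $\|x\|_2$, $\|x\|_\infty$, and $\|A\|_F$ for the Euclidean, maximum, and Frobenius norms, and $t_+=\max\{t,0\}$. The uniform probability measure on $S^{n-1}$ is $\sigma$. If $0\in\operatorname{int}K$, the gauge and the support function of $K$ are
$$
g_K(x)=\inf\{t>0:x\in tK\},\qquad h_K(x)=\max_{y\in K}\langle x,y\rangle .
$$
Both are nonnegative and sublinear. The Lipschitz constant of such a function $g$ is its maximum on $S^{n-1}$, and we set $M(g)=\int g\,d\sigma$. For an orthogonal matrix $U$ with columns $u_1,\ldots,u_n$, the \emph{sweep} along $U$ is
$$
S_U=S_{u_1}S_{u_2}\cdots S_{u_n},
$$
where $u_n$ is used first. Since $S_u$ preserves inclusions and fixes centered balls, any inclusion $rB\subset K\subset RB$ persists under later symmetrizations.

Throughout, $G$ is a standard Gaussian vector in $\R^n$, $Z=G/\sqrt n$, and $\Ent(f)=-\int f\log f$ is the entropy of a density $f$, or of a random vector with this density. The letters $c,C$ denote positive absolute constants that may change from line to line, and $C_R$ depends only on $R$.

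\subsection{Organization}

Section \ref{sec-rw} surveys earlier results. Section \ref{sec-sweep} studies the randomized double sweep. Section \ref{sec-eq} introduces variance equalization and states the main theorem. Section \ref{sec-low} compares our scheme with other choices of directions, and Section \ref{sec-conc} lists some remaining questions. All proofs are collected in the appendix.

\section{Related work}\label{sec-rw}

The first estimate of $N(n,\eps)$, due to Hadwiger, is of order $(C\sqrt n/\eps^2)^n$; see \cite{Kla04}. Bourgain, Lindenstrauss, and Milman \cite{BLM89} showed that $O(n\log n)$ steps give a ball up to a constant factor. The logarithm was removed by Klartag and Milman, whose result will be our starting point.

\begin{theorem}[\cite{KM03}]\label{thm-KM}
There is an absolute constant $R_0$ such that every convex body $K\subset\R^n$, $n\geq2$, with $\vol(K)=\vol(B)$ can be transformed by $3n$ Steiner symmetrizations into a body $K'$ with $R_0^{-1}B\subset K'\subset R_0B$.
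\end{theorem}

Random reflections have long been used for the Minkowski symmetrization $K\mapsto\frac12(K+R_uK)$, starting with \cite{BLM88}. Klartag \cite{Kla02} used whole orthonormal bases, both random ones and ones with uniformly small entries, to reach the error $C\log\log n/\sqrt{\log n}$ in $5n$ steps. We borrow this choice of bases. His bound for the Steiner symmetrization \cite{Kla04} is deduced from the Minkowski case through \eqref{mink}. The inner ball is obtained there by first reaching an outer accuracy of order $(c\eps)^n$, which costs powers of $n$.

Mani-Levitska \cite{ML86} proved almost sure convergence along independent uniform directions. Rates for such directions were given by Burchard and Fortier \cite{BF13} and by Coupier and Davydov \cite{CD14}. A direct stability approach was developed by Florentin and Segal \cite{FS15}, and lower bounds were found by Bianchi and Gronchi \cite{BG03}. For recent results on the convergence of symmetrization processes, we refer to \cite{KS26,Uli26}. To the best of our knowledge, no published bound is linear in $n$ even for a fixed small $\eps$.

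Several of our tools have precedents in other settings. Bounding the value of a game by a supremum over martingales is common in online learning \cite{RST15}. Lemma \ref{lem-block} combines Lindeberg's replacement method with Milman's concentration proof of Dvoretzky's theorem \cite{MS86}. Lemma \ref{lem-clt} is a conditional central limit theorem in entropy, in the spirit of Reeves \cite{Ree17}, and its use of Bochner's formula resembles that in \cite{BN12}. Lemma \ref{lem-gmd} is the geometric mean decomposition \cite{JHL05}, which is also the familiar way to symmetrize an ellipsoid into a ball.

\section{Randomized double sweep}\label{sec-sweep}

In this section, we show how averages over the sphere can be turned into uniform bounds. The procedure is given in Algorithm \ref{alg1}. It uses the Hartley matrix
$$
F_{ij}=\frac{1}{\sqrt n}\Big(\cos\frac{2\pi ij}{n}+\sin\frac{2\pi ij}{n}\Big),\qquad 1\leq i,j\leq n,
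$$
which is orthogonal and satisfies $|F_{ij}|\leq\sqrt{2/n}$.

\begin{algorithm}[htpb]
\caption{Randomized double sweep ($2n$ symmetrizations)}\label{alg1}
\begin{flushleft}
\textbf{Input:} A convex body $K\subset\R^n$.\\
1: Draw $U$ from the Haar measure on $SO(n)$.\\
2: Symmetrize along the columns of $U$, and then along the columns of $UF$.\\
\textbf{Output:} $K'=S_{UF}S_UK$.
\end{flushleft}
\end{algorithm}

\subsection{Comparison with martingale averages}

For $x\in\R^n$, let $\D(x)$ be the class of random vectors $d=(d_1,\ldots,d_n)$ with finitely many values that have the following property. For each $j$, conditionally on $d_1,\ldots,d_{j-1}$, the variable $d_j$ has mean zero and lies in an interval of length $2|x_j|$. For a function $g$ on $\R^n$ and an orthogonal matrix $U$, define $T_Ug$ by
$$
T_Ug(Ux)=\sup_{d\in\D(x)}\E[g(Ud)].
$$

\begin{theorem}\label{thm-comp}
Suppose that $K$ is a convex body with $0\in\operatorname{int}K$ and that $U$ is orthogonal. Then
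$$
g_{S_UK}\leq T_Ug_K\qquad\text{and}\qquad h_{S_UK}\leq T_Uh_K .
$$
\end{theorem}

\begin{remark}
Take $d_j=\pm x_j$ with independent fair signs. Then $\E[g(Ud)]$ is the average of $g$ over the images of $Ux$ under the $2^n$ products of the reflections $R_{u_j}$. This choice gives the second inequality, which is classical. For the gauge, the signs have to be biased according to the past and then recentered. The bias does not increase the second moment, and this is why the comparison loses no constant factor.
\end{remark}

\subsection{Inner and outer radii}

\begin{theorem}\label{thm-sweep}
Suppose that $n\geq3$ and $R^{-1}B\subset K\subset RB$. With probability at least $1-2e^{-n}$, the output $K'$ of Algorithm \ref{alg1} satisfies
$$
\max_{S^{n-1}}g_{K'}\leq M(g_K)+\frac{CR\log n}{n^{1/8}}
\qquad\text{and}\qquad
\max_{S^{n-1}}h_{K'}\leq M(h_K)+\frac{CR\log n}{n^{1/8}}.
$$
\end{theorem}

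\begin{remark}
For bounded $R$, the body $K'$ lies between centered balls of radii $1/M(g_K)-o(1)$ and $M(h_K)+o(1)$. These radii may differ by a constant factor. It therefore remains to bring both means close to the value determined by the volume.
\end{remark}

\section{Variance equalization}\label{sec-eq}

In this section, we use the conservation of volume in the form of conservation of entropy. For a density $f$, let $S_uf$ be obtained by symmetric decreasing rearrangement on every line parallel to $u$, and define $S_Uf$ accordingly. In Algorithm \ref{alg2}, the first sweep makes a density on the body close in entropy to a Gaussian, whose covariance need not be scalar. The second sweep equalizes the variances.

\begin{algorithm}[htpb]
\caption{Randomized sweep with variance equalization ($2n$ symmetrizations)}\label{alg2}
\begin{flushleft}
\textbf{Input:} A convex body $K\subset\R^n$.\\
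1: Put $\alpha=n^{-1/11}$. Let $f$ be the density proportional to $e^{-\alpha\|x\|_2^2/2}$ on $\sqrt nK$ and zero elsewhere.\\
2: Draw $U$ from the Haar measure on $SO(n)$, and form $\Sigma=\int xx^\top S_Uf(x)\,dx$.\\
3: Let $U'$ be the basis associated with $\Sigma$ in Lemma \ref{lem-gmd}.\\
\textbf{Output:} $K'=S_{U'}S_UK$.
\end{flushleft}
\end{algorithm}

\subsection{The mean of the gauge}

\begin{theorem}\label{thm-ent}
Suppose that $n\geq3$, $\vol(K)=\vol(B)$, and $R^{-1}B\subset K\subset RB$. With probability at least $1/2$, the output $K'$ of Algorithm \ref{alg2} satisfies
$$
M(g_{K'})\leq1+C_R\,n^{-1/22}.
$$
\end{theorem}

\begin{remark}
The constant $1$ is sharp. Indeed, $\int g_{K'}^{-n}\,d\sigma=1$, so $M(g_{K'})\geq1$ by Jensen's inequality.
\end{remark}

\subsection{Almost isometric rounding}

We apply Theorem \ref{thm-KM}, then Algorithm \ref{alg2}, and then Algorithm \ref{alg1} twice. The first run of Algorithm \ref{alg1} produces the inner ball. This forces the mean of the support function to be close to $1$, and the second run produces the outer ball.

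\begin{theorem}\label{thm-main}
There is an absolute constant $C$ with the following property. For every $n\geq2$ and every convex body $K\subset\R^n$ with $\vol(K)=\vol(B)$, there are at most $9n$ Steiner symmetrizations that transform $K$ into a body at Hausdorff distance at most $Cn^{-1/44}$ from $B$. In particular,
$$
N(n,\eps)\leq9n\qquad\text{whenever}\quad Cn^{-1/44}\leq\eps<1 .
$$
\end{theorem}

\begin{remark}
At the accuracy $\eps=Cn^{-1/44}$, the bound proved in \cite{Kla04} is of order $n^4\log^2n$, and the bound conjectured there is of order $n\log n$.
\end{remark}

\section{Comparison to other choices of directions}\label{sec-low}

The following elementary bounds put Theorem \ref{thm-main} in context. The first one, a standard observation, shows that its order is optimal.

\begin{proposition}\label{prop-low}
Let $n\geq3$.
\begin{itemize}
\item[(i)] For every $0<\eps<1$, we have $N(n,\eps)\geq n-1$.
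\item[(ii)] Let $K$ be a centered ellipsoid with semi-axes $2,\frac12,1,\ldots,1$, and let $0<\eps<1/2$. After $N$ symmetrizations along independent uniform directions, \eqref{goal} holds with probability at most
$$
\frac{2N}{(n-2)\log(1/(2\eps))}.
$$
\end{itemize}
\end{proposition}

Thus $O(n)$ independent directions give a vanishing error only with vanishing probability. Burchard and Fortier \cite{BF13} asked whether it helps to use orthogonal bases, or to adapt the directions to the input. For convex bodies in high dimension, the two devices together save a factor of order $\log n$ at the accuracy $Cn^{-1/44}$.

\section{Concluding remarks}\label{sec-conc}

We have shown that a linear number of Steiner symmetrizations rounds every convex body almost isometrically. The nonlinearity of the operation enters only through the bias of a martingale and through conditional variances. Random orthogonal hyperplanes allow both to be estimated with asymptotically sharp constants.

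Two questions are left open. The first is the best constant in place of $9$, which is at least $1$ by Proposition \ref{prop-low}. The second is how small $\eps$ can be made with $O(n)$ steps. In particular, we do not know whether $N(n,n^{-A})=O_A(n)$ for every $A>0$.

\section{Appendix. Proof of the main results}

Apart from Theorem \ref{thm-KM}, we rely on the following standard facts.

\begin{itemize}
\item[(F1)] \emph{Concentration} \cite{Mec19,MS86}. Let $n\geq3$, and let $\phi$ be $L$-Lipschitz on $S^{n-1}$, or on $SO(n)$ with the Frobenius distance. Under the uniform measure, $\Pr(\phi\geq\E\phi+t)\leq e^{-cnt^2/L^2}$ for $t>0$.
\item[(F2)] \emph{The Brascamp-Lieb inequality} \cite{BL76}. Under a density $e^{-\varphi}$ with $\nabla^2\varphi\succ0$, we have $\Var\phi\leq\E\langle(\nabla^2\varphi)^{-1}\nabla\phi,\nabla\phi\rangle$. Call a density $f$ \emph{$a$-strongly log-concave} if $e^{a\|x\|_2^2/2}f$ is log-concave. Such a density has covariance at most $a^{-1}I$, and its marginals are $a$-strongly log-concave.
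\item[(F3)] \emph{Stam's inequality} \cite{Sta59}. A smooth density $p$ on $\R$ with Fisher information $J=\int(p')^2/p$ satisfies $2\Ent(p)\geq\log(2\pi e/J)$.
\item[(F4)] \emph{Talagrand's inequality} \cite{Tal96}. A random vector $X$ in $\R^n$ with a density can be coupled with $G$ so that
$$
\E\|X-G\|_2^2\leq\E\|X\|_2^2+n\log(2\pi)-2\Ent(X).
$$
The right-hand side is twice the relative entropy of $X$ with respect to $G$.
\end{itemize}

\subsection{Proof of Theorems \ref{thm-comp} and \ref{thm-sweep}}

We begin with a single symmetrization.

\begin{lemma}\label{lem-step}
Let $0\in\operatorname{int}K$, $y\perp u$, and $t\in\R$. There is a mean-zero random variable $\xi$, with at most two values and lying in an interval of length $2|t|$, such that
$$
g_{S_uK}(y+tu)\leq\E[g_K(y+\xi u)].
$$
\end{lemma}

\begin{proof}
By the symmetry of $S_uK$, we may assume that $t\geq0$. Put $p(s)=g_K(y+su)$. If both points $y+(m\pm t)u$ lie in $\lambda K$, then the chord of $\lambda K$ over $y$ has length at least $2t$, and so $y+tu\in\lambda S_uK$. Therefore
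\begin{equation}\label{chord}
g_{S_uK}(y+tu)\leq\max\{p(m-t),p(m+t)\}\qquad\text{for all }m\in\R.
\end{equation}
Suppose that $p(m-t)=p(m+t)$ for some $m\in[-t,t]$. Since $m-t\leq0\leq m+t$, there is a mean-zero $\xi$ with values in $\{m-t,m+t\}$, and \eqref{chord} gives the claim.

Otherwise, the continuous function $p(m+t)-p(m-t)$ has constant sign on $[-t,t]$. Take $m=t$ if this sign is negative, and $m=-t$ if it is positive. In both cases the maximum in \eqref{chord} equals $p(0)$, so $\xi=0$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-comp}]
Let $K_{n+1}=K$ and $K_j=S_{u_j}K_{j+1}$, so that $K_1=S_UK$. Fix $x\in\R^n$. Given the values of $d_1,\ldots,d_{j-1}$, let $d_j$ have the law supplied by Lemma \ref{lem-step} for the body $K_{j+1}$, the direction $u_j$, and
$$
y=\sum_{i<j}d_iu_i+\sum_{i>j}x_iu_i,\qquad t=x_j .
$$
Then $d\in\D(x)$, and chaining the $n$ inequalities yields $g_{K_1}(Ux)\leq\E[g_K(Ud)]$. For the support function, \eqref{mink} gives
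$$
h_{S_uK}(y+tu)\leq\tfrac12h_K(y+tu)+\tfrac12h_K(y-tu),
$$
and the same argument applies with fair signs.
\end{proof}

\begin{lemma}\label{lem-D}
Let $d\in\D(x)$. Then:
\begin{itemize}
\item[(i)] $|d_j|\leq2|x_j|$ for all $j$, and $\E\|d\|_2^2\leq\|x\|_2^2$;
\item[(ii)] $\E\|Ad\|_2^2\leq\|x\|_\infty^2\|A\|_F^2$ for every matrix $A$ with $n$ columns;
\item[(iii)] $\E(\|d\|_2^2-\|x\|_2^2)_+\leq2\|x\|_\infty\|x\|_2$;
\item[(iv)] $\E e^{\langle a,d\rangle}\leq\exp\big(\frac12\sum_ja_j^2x_j^2\big)$ for all $a\in\R^n$.
\end{itemize}
\end{lemma}

\begin{proof}
A mean-zero variable in an interval of length $2|x_j|$ is bounded by $2|x_j|$ and has variance at most $x_j^2$. Since martingale differences are orthogonal, (i) and (ii) follow. For (iii), put
$$
Q=\sum_j\big(d_j^2-\E[d_j^2\mid d_1,\ldots,d_{j-1}]\big).
$$
Then $\|d\|_2^2-\|x\|_2^2\leq Q$ and $\E Q^2\leq\sum_j\E d_j^4\leq4\sum_jx_j^4$. Finally, (iv) is Hoeffding's lemma, applied conditionally to $d_n,\ldots,d_1$ in turn.
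\end{proof}

The next lemma replaces a short block of the martingale by a Gaussian step. Its failure probability is small enough for a union bound over all starting points.

\begin{lemma}\label{lem-block}
Let $n\geq3$, let $\Phi:\R^n\to\R$ be convex with $\Lambda$-Lipschitz gradient, and let $y\in\R^n$. Suppose that $x$ has at most $m$ nonzero entries, $\|x\|_2=\rho$, and $\|x\|_\infty\leq\tau$. If $U$ is uniform on $SO(n)$ and $t\geq1$, then with probability at least $1-e^{-cnt^2}$,
$$
\sup_{d\in\D(x)}\E_d[\Phi(y+Ud)]\leq\E[\Phi(y+\rho Z)]+C\Lambda\Big(\rho^2\sqrt{\frac{m\log n}{n}}+\rho\tau t\Big).
$$
\end{lemma}

\begin{proof}
We may assume that $\rho>0$. Define
$$
\Psi(v)=\Phi(y+v)-\Phi(y)-\langle\nabla\Phi(y),v\rangle,\qquad
\Gamma(U)=\sup_{d\in\D(x)}\E_d[\Psi(Ud)].
$$
Since $d$ and $Z$ have mean zero, it suffices to compare $\Gamma(U)$ with $\E[\Psi(\rho Z)]$. The function $\Psi$ is convex, attains its minimum $0$ at the origin, and satisfies $\|\nabla\Psi(v)\|_2\leq\Lambda\|v\|_2$. In particular, it is $2\Lambda\rho$-Lipschitz on $2\rho B$. Every $d\in\D(x)$ takes its values in the set $\Omega$ of vectors in $2\rho B$ supported on the support of $x$.

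We first bound the mean of $\Gamma$. The spherical average $\psi(r)=\int\Psi(r\theta)\,d\sigma(\theta)$ satisfies $0\leq\psi'(r)\leq\Lambda r$ for $r\geq0$. Hence
\begin{equation}\label{psi}
\psi(r)\leq\psi(s)+\tfrac\Lambda2(r^2-s^2)_+\qquad\text{for all }r,s\geq0.
\end{equation}
For fixed $v\in\Omega$, the vector $Uv$ is uniform on the sphere of radius $\|v\|_2$, and $\theta\mapsto\Psi(\|v\|_2\theta)$ is $4\Lambda\rho^2$-Lipschitz on $S^{n-1}$. The set $\Omega$ has a $(\rho/n)$-net with at most $(1+4n)^m$ points. Applying (F1) on this net, and the Lipschitz bounds on $\Psi$ and $\psi$ off the net, we get
$$
\E_U\sup_{v\in\Omega}\big(\Psi(Uv)-\psi(\|v\|_2)\big)\leq C\Lambda\rho^2\sqrt{m\log n/n}.
$$
By \eqref{psi} and Lemma \ref{lem-D}(iii), every $d\in\D(x)$ satisfies $\E[\psi(\|d\|_2)]\leq\psi(\rho)+\Lambda\rho\tau$. Using \eqref{psi} again, together with $\Var\|Z\|_2^2=2/n$, we have
$$
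\psi(\rho)\leq\E[\psi(\rho\|Z\|_2)]+\Lambda\rho^2/\sqrt n=\E[\Psi(\rho Z)]+\Lambda\rho^2/\sqrt n .
$$
Together, these estimates give
$$
\E[\Gamma(U)]\leq\E[\Psi(\rho Z)]+C\Lambda\rho^2\sqrt{m\log n/n}+\Lambda\rho\tau .
$$

We now bound the fluctuations. For orthogonal matrices $U,U'$ and $d\in\D(x)$, Lemma \ref{lem-D}(ii) gives
$$
\E_d|\Psi(Ud)-\Psi(U'd)|\leq2\Lambda\rho\,\E_d\|(U-U')d\|_2\leq2\Lambda\rho\tau\|U-U'\|_F .
$$
Thus $\Gamma$ is a supremum of $2\Lambda\rho\tau$-Lipschitz functions, and it has the same Lipschitz bound. The lemma follows from (F1).
\end{proof}

\begin{lemma}\label{lem-flat}
Let $n\geq3$, let $g$ be nonnegative, sublinear, and $1$-Lipschitz, and put $\tau_0=\sqrt{8\log n/n}$. If $U$ is uniform on $SO(n)$, then with probability at least $1-e^{-n}$,
$$
T_Ug(Ux)\leq M(g)\|x\|_2+Cn^{-1/8}\log n
$$
for all $x$ with $\|x\|_2\leq2$ and $\|x\|_\infty\leq\tau_0$.
\end{lemma}

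\begin{proof}
Rounding each $|x_j|$ up to a multiple of $n^{-2}$ enlarges $\D(x)$ and increases $\|x\|_2$ by at most $n^{-3/2}$. It therefore suffices to treat the finite set
$$
\mathcal X=\{x\in n^{-2}\mathbb Z^n:\ \|x\|_2\leq3,\ \|x\|_\infty\leq2\tau_0\}.
$$
Put $\Lambda=n^{1/8}$ and define
$$
\Phi_0(y)=\min_w\Big\{g(w)+\frac\Lambda2\|y-w\|_2^2\Big\},\qquad
\Phi_s(y)=\E[\Phi_0(y+\sqrt s\,Z)].
$$
The Moreau envelope $\Phi_0$ is convex and $1$-Lipschitz, its gradient is $\Lambda$-Lipschitz, and $g-1/(2\Lambda)\leq\Phi_0\leq g$. The first three properties pass to every $\Phi_s$.

Split $\{1,\ldots,n\}$ into consecutive blocks $I_1,\ldots,I_q$ of size at most $m=\lceil\sqrt n\rceil$, with $q\leq\sqrt n+1$. For $x\in\mathcal X$, let $x^{(k)}$ agree with $x$ on $I_k$ and vanish elsewhere. Put
$$
\rho_k=\|x^{(k)}\|_2,\qquad s_k=\sum_{l>k}\rho_l^2 .
$$
Then $\E[\Phi_{s_k}(y+\rho_kZ)]=\Phi_{s_{k-1}}(y)$.

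Choose an $n^{-2}$-net of $6B$ with at most $(1+12n^2)^n$ points. There are at most $e^{Cn\log n}$ triples $(x,k,y)$ with $x\in\mathcal X$, $1\leq k\leq q$, and $y$ in the net. For each triple, apply Lemma \ref{lem-block} to $\Phi_{s_k}$ and $x^{(k)}$, with $t$ a sufficiently large constant multiple of $\sqrt{\log n}$. A union bound shows that, with probability at least $1-e^{-n}$,
\begin{equation}\label{bellman}
\sup_{d\in\D(x^{(k)})}\E_d[\Phi_{s_k}(y+Ud)]\leq\Phi_{s_{k-1}}(y)+e_k
\end{equation}
for all $x\in\mathcal X$, all $k$, and all $y\in6B$, where
$$
e_k=C\Lambda\big(\rho_k^2\,n^{-1/4}\sqrt{\log n}+\rho_k\,n^{-1/2}\log n\big)+2n^{-2}.
$$
The last term accounts for passing from the net to $6B$.

Fix such a $U$, and let $x\in\mathcal X$ and $d\in\D(x)$. Put $Y_0=0$ and $Y_k=\sum_{j\in I_1\cup\cdots\cup I_k}d_ju_j$. By Lemma \ref{lem-D}(i), $Y_k\in6B$. Conditionally on the earlier blocks, the $k$-th block of $d$ belongs to $\D(x^{(k)})$. Hence \eqref{bellman} gives
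$$
\E[\Phi_{s_k}(Y_k)]\leq\E[\Phi_{s_{k-1}}(Y_{k-1})]+e_k .
$$
Since $\sum_k\rho_k^2\leq9$ and $\sum_k\rho_k\leq3\sqrt q$, we have $\sum_ke_k\leq C\Lambda n^{-1/4}\log n$. Summing over $k$, and noting that $s_q=0$ and $s_0=\|x\|_2^2$, we obtain
$$
\E[g(Ud)]\leq\frac1{2\Lambda}+\Phi_{s_0}(0)+C\Lambda n^{-1/4}\log n .
$$
Finally, $\Phi_{s_0}(0)\leq\|x\|_2\,\E[g(Z)]=\|x\|_2M(g)\,\E\|Z\|_2\leq\|x\|_2M(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sweep}]
Let $g$ be either $g_K/R$ or $h_K/R$. With probability at least $1-2e^{-n}$, the conclusion of Lemma \ref{lem-flat} holds for both functions. By two applications of Theorem \ref{thm-comp}, it suffices to bound $T_{UF}T_Ug$ on the unit sphere.

Let $\|x\|_2=1$ and $d\in\D(x)$. Then $\|Fd\|_2\leq2$. Since $F_{ij}^2\leq2/n$, Lemma \ref{lem-D}(iv) gives
$$
\Pr(\|Fd\|_\infty>\tau_0)\leq2n\,e^{-n\tau_0^2/4}=2/n .
$$
On this exceptional event we use the bound $T_Ug(UFd)\leq\|Fd\|_2\leq2$, which follows from Lemma \ref{lem-D}(i). On its complement we use Lemma \ref{lem-flat}. Hence
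$$
\E[T_Ug(UFd)]\leq M(g)\,\E\|d\|_2+Cn^{-1/8}\log n+4/n\leq M(g)+Cn^{-1/8}\log n .
$$
Taking the supremum over $d$ and multiplying by $R$ completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm-ent} and \ref{thm-main}}

For a random vector $X$ and an orthogonal matrix $U$, write $X_j=\langle X,u_j\rangle$ and $X_{<j}=(X_1,\ldots,X_{j-1})$, and set
$$
v_j(X,U)=\E[\Var(X_j\mid X_{<j})]=\min_\phi\E\big(X_j-\phi(X_{<j})\big)^2 .
$$

\begin{lemma}\label{lem-var}
Let $X$ have a bounded density $f$ that vanishes outside a convex body $L$. Then $S_Uf$ vanishes almost everywhere outside $S_UL$, $\Ent(S_Uf)=\Ent(f)$, and
$$
\int\langle x,u_j\rangle^2\,S_Uf(x)\,dx\leq v_j(X,U),\qquad1\leq j\leq n.
$$
\end{lemma}

\begin{proof}
Rearrangement along $u$ preserves the distribution of the values of a density on each line parallel to $u$. It therefore preserves the entropy and the marginal on $u^\perp$, and the support has the stated property.

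A centered interval minimizes $\int t^2\,dt$ among sets of given length. Applying this to level sets, we see that the rearrangement $p^*$ of a function $p\geq0$ on $\R$ satisfies
\begin{equation}\label{rearr}
\int t^2p^*(t)\,dt\leq\int(t-a)^2p(t)\,dt\qquad\text{for all }a\in\R.
\end{equation}
The steps that precede the one along $u_j$ use $u_n,\ldots,u_{j+1}$, so they preserve the joint law of the first $j$ coordinates. In the step along $u_j$, apply \eqref{rearr} on each line with $a=\E[X_j\mid X_{<j}]$, evaluated on that line. The second moment of the $j$-th coordinate is then at most $v_j(X,U)$. The remaining steps preserve the law of this coordinate.
\end{proof}

\begin{lemma}\label{lem-gmd}
For every positive definite $n\times n$ matrix $\Sigma$, there is an orthonormal basis $u_1',\ldots,u_n'$ such that, for each $j$,
$$
\min\big\{\langle\Sigma w,w\rangle:\ w\in u_j'+\spn(u_1',\ldots,u_{j-1}')\big\}=(\det\Sigma)^{1/n}.
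$$
\end{lemma}

\begin{proof}
The number $\lambda=(\det\Sigma)^{1/n}$ lies between the extreme eigenvalues of $\Sigma$. Hence some unit vector $u_1'$ satisfies $\langle\Sigma u_1',u_1'\rangle=\lambda$. On $(u_1')^\perp$, the quadratic form $w\mapsto\min_t\langle\Sigma(w+tu_1'),w+tu_1'\rangle$ is a Schur complement with determinant $\lambda^{n-1}$. The lemma follows by induction on $n$.
\end{proof}

The following lemma says that the conditional laws along a random direction are nearly Gaussian, with nearly equal variances.

\begin{lemma}\label{lem-clt}
Let $Y$ have a density $e^{-\varphi}$ on $\R^k$, where $\varphi$ is smooth and its derivatives of each order at least two are bounded. Suppose that $aI\preceq\nabla^2\varphi\preceq bI$ with $a>0$. For a unit vector $u$, let $v(u)$ be the expected conditional variance, and $\eta(u)$ the conditional entropy, of $\langle Y,u\rangle$ given the projection of $Y$ onto $u^\perp$. If $u$ is uniform on $S^{k-1}$, then
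$$
\Theta(u):=\log\big(2\pi e\,v(u)\big)-2\eta(u)\geq0
\qquad\text{and}\qquad
\E[\Theta(u)]\leq\frac{14}{k}\Big(\frac ba\Big)^3.
$$
\end{lemma}

\begin{proof}
Nonnegativity follows from the maximal entropy of the Gaussian law and Jensen's inequality. Put $\xi=\langle\nabla^2\varphi(Y)u,u\rangle\in[a,b]$. Applying (F2) on each line parallel to $u$, we get $v(u)\leq\E_Y[1/\xi]$. The Fisher information of the conditional law on such a line is the conditional mean of $\xi$. Thus (F3) and Jensen's inequality give $2\eta(u)\geq\log(2\pi e/\E_Y\xi)$. If $\xi'$ is an independent copy of $\xi$ for the same $u$, then
\begin{equation}\label{theta}
\Theta(u)\leq\log\big(\E_Y[\xi]\,\E_Y[1/\xi]\big)\leq\E_Y[\xi]\,\E_Y[1/\xi]-1
=\E\frac{(\xi-\xi')^2}{2\xi\xi'}\leq\frac{\Var_Y\xi}{a^2}.
\end{equation}
For fixed $Y$, we have $\E_u\xi=\Delta\varphi(Y)/k$ and
$$
\Var_u\xi\leq\frac{2\|\nabla^2\varphi(Y)\|_F^2}{k(k+2)}\leq\frac{2b^2}{k}.
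$$
Bounding $\E_u\Var_Y\xi$ by the total variance of $\xi$, we obtain
\begin{equation}\label{total}
\E_u\Var_Y\xi\leq\frac{2b^2}{k}+\frac{\Var(\Delta\varphi(Y))}{k^2}.
\end{equation}

It remains to estimate the last variance. All expectations below are taken under $e^{-\varphi}$. The integrations by parts are justified by the growth assumptions and the Gaussian tails of this density. First, $\E\|\nabla\varphi\|_2^2=\E\Delta\varphi\leq kb$. Next, let $\mathcal L=\Delta-\langle\nabla\varphi,\nabla\,\cdot\,\rangle$. Bochner's formula
$$
\E(\mathcal L\phi)^2=\E\|\nabla^2\phi\|_F^2+\E\langle\nabla^2\varphi\,\nabla\phi,\nabla\phi\rangle,
$$
applied with $\phi=\varphi$, gives $\E(\Delta\varphi-\|\nabla\varphi\|_2^2)^2\leq2kb^2$. Finally, (F2) gives
$$
\Var\big(\|\nabla\varphi\|_2^2\big)\leq a^{-1}\E\|2\nabla^2\varphi\,\nabla\varphi\|_2^2\leq4kb^3/a .
$$
Therefore $\Var(\Delta\varphi)\leq4kb^2+8kb^3/a\leq12kb^3/a$. Substituting this into \eqref{total} and \eqref{theta} proves the lemma.
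\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ent}]
Let $L=\sqrt nK$, and let $\alpha$ and $f$ be as in Algorithm \ref{alg2}. By Stirling's formula,
\begin{equation}\label{stirling}
\Big|\log\vol(L)-\frac n2\log(2\pi e)\Big|\leq C\log n .
\end{equation}
Since $L\subset R\sqrt nB$, we have $f\leq e^{\alpha R^2n/2}/\vol(L)$. As $\log n\leq C\alpha n$, it follows that
\begin{equation}\label{entlow}
\Ent(f)\geq\frac n2\log(2\pi e)-C_R\,\alpha n .
\end{equation}
Let $X$ have density $f$, and put $\widehat X=X+\alpha G$ with $G$ independent of $X$. We proceed in three steps.

\emph{Step 1. Properties of $\widehat X$.} Since $L\supset R^{-1}\sqrt nB$, we have
$$
\E[g_L(\widehat X)]\leq1+\alpha\,\E[g_L(G)]\leq1+\alpha R .
$$
We compare the law of $\widehat X$ with the density proportional to $e^{-ng_L}$, whose normalizing constant is $n!\,n^{-n}\vol(L)$. Nonnegativity of relative entropy, \eqref{stirling}, and Stirling's formula give
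\begin{equation}\label{entup}
\Ent(\widehat X)\leq n\,\E[g_L(\widehat X)]+\log\big(n!\,n^{-n}\vol(L)\big)\leq\frac n2\log(2\pi e)+C_R\,\alpha n .
\end{equation}

Let $P$ be the orthogonal projection onto any nonzero subspace, and let $e^{-\varphi}$ be the density of $P\widehat X$ on that subspace. Differentiating the Gaussian convolution, we find
$$
\nabla^2\varphi(y)=\alpha^{-2}I-\alpha^{-4}\operatorname{Cov}(PX\mid P\widehat X=y).
$$
By (F2), the law of $PX$ is $\alpha$-strongly log-concave. The conditional law above is then $(\alpha+\alpha^{-2})$-strongly log-concave, and so
\begin{equation}\label{hess}
\frac\alpha2I\preceq\frac{\alpha}{1+\alpha^3}I\preceq\nabla^2\varphi\preceq\alpha^{-2}I .
\end{equation}
The higher derivatives of $\varphi$ are constant multiples of cumulants of this conditional law. They are bounded because $X$ is bounded.

\emph{Step 2. The random sweep.} Let $E_k=\spn(u_1,\ldots,u_k)$. Conditionally on $E_k$, the vector $u_k$ is uniform on the unit sphere of $E_k$, and $E_{k-1}=E_k\cap u_k^\perp$. By \eqref{hess}, Lemma \ref{lem-clt} applies to the projection of $\widehat X$ onto $E_k$, with $b/a=2\alpha^{-3}$. By the chain rule, the conditional entropies of $\widehat X_k$ given $\widehat X_{<k}$ add up to $\Ent(\widehat X)$. Hence the random variable
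$$
\sum_{k=1}^n\log\big(2\pi e\,v_k(\widehat X,U)\big)-2\Ent(\widehat X)
$$
is nonnegative, and its mean is at most $C\alpha^{-9}\log n=Cn^{9/11}\log n\leq C\alpha n$. By Markov's inequality and \eqref{entup}, with probability at least $1/2$,
\begin{equation}\label{prod}
\frac1n\sum_{k=1}^n\log v_k(\widehat X,U)\leq C_R\,\alpha .
\end{equation}
Fix such a $U$. The coordinates $G_1,\ldots,G_n$ are independent of each other and of $X$, so
$$
v_k(X,U)=\E[\Var(X_k\mid X_{<k},G_{<k})]\leq\E[\Var(X_k\mid\widehat X_{<k})]\leq v_k(\widehat X,U).
$$
Hadamard's determinant inequality, Lemma \ref{lem-var}, and \eqref{prod} now show that the matrix $\Sigma$ in Algorithm \ref{alg2} satisfies
$$
(\det\Sigma)^{1/n}\leq\Big(\prod_{k=1}^nv_k(X,U)\Big)^{1/n}\leq1+C_R\,\alpha .
$$

\emph{Step 3. The equalizing sweep.} Let $X'$ and $X''$ have the densities $S_Uf$ and $S_{U'}S_Uf$, respectively. Restricting $\phi$ to linear functions in the definition of $v_j$, and using Lemma \ref{lem-gmd}, we get $v_j(X',U')\leq(\det\Sigma)^{1/n}$ for all $j$. By Lemma \ref{lem-var},
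$$
X''\in\sqrt nK'\ \text{almost surely},\qquad\Ent(X'')=\Ent(f),\qquad\E\|X''\|_2^2\leq(1+C_R\,\alpha)n .
$$
By \eqref{entlow} and (F4), there is a coupling with $\E\|X''-G\|_2^2\leq C_R\,\alpha n$. Since $K'\supset R^{-1}B$, the gauge $g_{K'}$ is $R$-Lipschitz. Therefore
$$
M(g_{K'})\,\E\|Z\|_2=\E[g_{K'}(Z)]\leq1+\frac{R}{\sqrt n}\,\E\|X''-G\|_2\leq1+C_R\sqrt\alpha .
$$
Finally, (F2) gives $\Var\|G\|_2\leq1$, so $\E\|Z\|_2\geq\sqrt{1-1/n}$. Since $\sqrt\alpha=n^{-1/22}$, the theorem follows.
\end{proof}

One more lemma is needed to pass from the inner ball to the support function.

\begin{lemma}\label{lem-width}
Suppose that $\vol(K)=\vol(B)$ and $(1-\delta)B\subset K\subset RB$, where $0\leq\delta\leq1/2$. Then $M(h_K)\leq1+2R\sqrt\delta$.
\end{lemma}

\begin{proof}
For $\theta\in S^{n-1}$, let $r(\theta)=1/g_K(\theta)$, and let $\nu$ be an outer unit normal to $K$ at $r(\theta)\theta$. Then
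$$
1-\delta\leq h_K(\nu)=r(\theta)\langle\theta,\nu\rangle\leq r(\theta).
$$
Consequently,
$$
\|\theta-\nu\|_2^2\leq\frac{2(r(\theta)-1+\delta)}{r(\theta)}\leq4\big(r(\theta)-1+\delta\big).
$$
Since $h_K$ is $R$-Lipschitz, we obtain $h_K(\theta)\leq r(\theta)+2R\sqrt{r(\theta)-1+\delta}$. The volume condition reads $\int r^n\,d\sigma=1$, so $\int r\,d\sigma\leq1$. Integrating over $\theta$ and using Jensen's inequality, we get the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-KM}, $3n$ symmetrizations produce a body $K^{(0)}$ with $R_0^{-1}B\subset K^{(0)}\subset R_0B$. These inclusions hold for all later bodies. If $n$ is below any fixed absolute constant, then $K^{(0)}$ already satisfies the conclusion for a suitable $C$. We therefore assume that $n$ is large.

By Theorem \ref{thm-ent}, $2n$ further symmetrizations produce a body $K^{(1)}$ with
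$$
M(g_{K^{(1)}})\leq1+Cn^{-1/22}.
$$
By the first estimate of Theorem \ref{thm-sweep}, $2n$ more produce a body $K^{(2)}$ with
$$
K^{(2)}\supset(1-\delta)B,\qquad\delta=Cn^{-1/22}\leq1/2 .
$$
Lemma \ref{lem-width} gives $M(h_{K^{(2)}})\leq1+Cn^{-1/44}$. By the second estimate of Theorem \ref{thm-sweep}, a last group of $2n$ symmetrizations produces a body $K^{(3)}\subset(1+Cn^{-1/44})B$. This body still contains $(1-\delta)B$. The total number of steps is $3n+2n+2n+2n=9n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-low}}

\begin{proof}
Symmetrization along $u$ preserves the projection onto $u^\perp$. Hence
\begin{equation}\label{proj}
h_{S_uK}(w)=h_K(w)\qquad\text{for all }w\perp u.
\end{equation}

(i) Take a centered ellipsoid with $n-1$ semi-axes equal to $2$ and one equal to $2^{1-n}$. Given at most $n-2$ directions, some unit vector $w$ is orthogonal to all of them and to the short axis. By \eqref{proj}, the support function at $w$ remains equal to $2$, so \eqref{goal} fails.

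(ii) Steiner symmetrization maps centered ellipsoids to centered ellipsoids. For such an ellipsoid, write $h_K(w)^2=\langle Aw,w\rangle$. Let $\lambda_+\geq\lambda_-$ be the extreme eigenvalues of $A$, with orthonormal eigenvectors $v_+,v_-$, and put $\gamma=\lambda_+-\lambda_-$. The normalized projections $w_\pm$ of $v_\pm$ onto $u^\perp$ are defined almost surely, and they satisfy
$$
h_K(w_+)^2\geq\lambda_+-\gamma\langle u,v_+\rangle^2,\qquad
h_K(w_-)^2\leq\lambda_-+\gamma\langle u,v_-\rangle^2 .
$$
By \eqref{proj}, the gap after one step is at least $\gamma\zeta$, where $\zeta=1-\langle u,v_+\rangle^2-\langle u,v_-\rangle^2$. For uniform $u$, we have $\Pr(\zeta\leq s)=s^{(n-2)/2}$ on $[0,1]$, so $\E[\log(1/\zeta)]=2/(n-2)$.

The initial gap is $15/4$, whereas \eqref{goal} forces the final gap to be at most $4\eps$. In that event, the values $\zeta_1,\ldots,\zeta_N$ arising in the $N$ steps satisfy $\sum_i\log(1/\zeta_i)\geq\log(1/(2\eps))$. The claim follows from Markov's inequality.
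\end{proof}

\end{document}
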